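\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Pb}{{\mathbb P}}
\newcommand{\Av}{{\rm Av}}

\begin{document}

\title{\bf The conjugacy problem for actions of completely positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a countably infinite amenable group and let $0<h\le\infty$. We
prove that isomorphism of free $G$-actions with completely positive entropy
equal to $h$ is a complete orbit equivalence relation: the orbit relation of
every Borel action of a Polish group is Borel reducible to it. For $G=\Z$
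this determines the complexity of the classification of $K$-automorphisms.
Among the corollaries is the fact that every countably infinite amenable
group has non-Bernoulli actions of completely positive entropy.
\end{abstract}

\noindent {\bf 0. Introduction}. The Rokhlin lemma implies that the conjugacy
class of one aperiodic automorphism approximates every other aperiodic
automorphism. Bezuglyi, Dooley and Medynets [BDM] proved the lemma and this
consequence for homeomorphisms of a Cantor set, and Ornstein and Weiss
[OW1, OW2] extended the measurable lemma to amenable groups. Thus finite
towers cannot tell two systems apart, and one is led to ask how difficult the
conjugacy problem really is. The following notion makes the question precise.

\begin{definition}
An equivalence relation $E$ is Borel reducible to an equivalence relation $F$
if there is a Borel map $f$ such that $xEy\Leftrightarrow f(x)Ff(y)$. We call
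$F$ complete if the orbit relation of every Borel action of a Polish group on
a standard Borel space is Borel reducible to $F$.
\end{definition}

For minimal homeomorphisms the answer was found recently. Their conjugacy is
as complicated as isomorphism of countable graphs on a Cantor set [D1], and
it is complete on general compact metric spaces [D2]. Isomorphism of ergodic
automorphisms is known not to be classifiable by countable structures
[Hj2, FW1] and not to be Borel [FRW]; see [FW2] for other groups. The
question of its completeness is posed in [B].

At the other extreme are the Bernoulli shifts, which are classified by
entropy [O, OW2]. Our subject is the class of actions closest to them. A
probability preserving action of a countably infinite amenable group $G$ has
{\it completely positive entropy} (is {\it c.p.e.}) if each nontrivial factor
has positive entropy. For $G=\Z$ these are the $K$-automorphisms. Ornstein
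and Shields [OS] found uncountably many $K$-automorphisms with the same
entropy, and Gerber and Kunde [GK] proved that isomorphism of
$K$-automorphisms is not Borel. Dooley, Golodets, Rudolph and Sinel'shchikov
[DGRS] constructed non-Bernoulli c.p.e.\ actions of amenable groups having an
element of infinite order. As far as we know, even their existence was open
for general amenable groups.

Actions are taken on a fixed nonatomic standard probability space, and the
space of actions carries the weak topology. We prove the following.

\begin{theorem}\label{main}
Let $G$ be a countably infinite amenable group and let $0<h\le\infty$. Then
isomorphism of free c.p.e.\ actions of $G$ with entropy $h$ is complete. In
particular, isomorphism of $K$-automorphisms with entropy $h$ is complete.
\end{theorem}

This is the largest possible complexity, because isomorphism is itself
induced by an action of a Polish group. The main step is a construction that
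places the whole classification of ergodic $\Z^d$-actions inside the c.p.e.\
class.

\begin{theorem}\label{machine}
Let $G$ and $h$ be as above, and let $d\ge1$. There is a continuous map
$\alpha\mapsto X_\alpha$ from ergodic probability preserving actions of
$\Z^d$ to free c.p.e.\ actions of $G$ with entropy $h$ such that $X_\alpha$
and $X_\beta$ are isomorphic if and only if $\alpha$ and $\beta$ are. If
$\beta$ is a factor of $\alpha$, then $X_\beta$ is a factor of $X_\alpha$.
\end{theorem}

The idea is as follows. The Rokhlin lemma gives independent, more and more
invariant functions on a Bernoulli shift. From them we build an extension
carrying a sequence of bits, all but finitely many of which are preserved by
any isomorphism. These bits define a $\Z^d$-valued cocycle, by which we
attach $\alpha$. This occupies Sections 1 and 2. In Sections 3 and 4 we
encode an arbitrary orbit relation by measure classes, and measure classes by
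ergodic $\Z^3$-actions. Section 5 contains corollaries.

Several ingredients have earlier sources. The chain of polynomials in
Section 1 is modelled on Tsirelson's finite field examples of nonstandard
filtrations in the sense of Vershik (see [CL]). Proposition \ref{conc} is a
form of the blowing-up property [MS]. Recovering an action from its extension
by an ergodic cocycle is a known device in the theory of Rokhlin cocycles
(cf.\ [LL]). Section 3 uses an approximate version of Fra\"\i ss\'e's method.
Section 4 uses the observation that an unordered infinite sample remembers
only the class of a measure (cf.\ [Ts]).
\\

\noindent {\bf 1. Extensions of a Bernoulli shift}. Fix $G$, $h$ and $d$. Let
$f$ be a function on a $G$-space and let $W\subset G$ be finite. The
{\it $W$-name of $f$} at $x$ is $(f(gx))_{g\in W}$, and we write
$\Av_Wf(x)=|W|^{-1}\sum_{g\in W}f(gx)$. We need two facts about Bernoulli
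shifts.

\begin{proposition}\label{rokhlin}
Let $\Xi$ be a nonempty finite set and let $0<p<1$. Consider the Bernoulli
shift $Y=(\Xi\cup\{*\})^G$ in which each symbol of $\Xi$ has probability
$p/|\Xi|$. For every finite $W\subset G$ and $\e>0$ there is a uniformly
distributed function $\xi:Y\to\Xi$ which is constant on $Ws$ for all $s$
outside a set of measure less than $\e$.
\end{proposition}
{\it Proof.} Let $\pi(s)$ be the pattern of stars in $s$, and call a pattern
marked if it has no star at the identity. The action on patterns is free. By
the Rokhlin lemma for amenable groups [OW1], its orbit relation is almost
everywhere the union of an increasing sequence of finite Borel equivalence
relations $R_j$.

Fix $j$, and select in a Borel way one marked pattern in each $R_j$-class
that has one. Let $\gamma(\pi)\in G$ carry $\pi$ to the selected pattern of
its class. If there is none, let $\gamma(\pi)$ be the first element of $G$
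carrying $\pi$ to a marked pattern. Define $\xi(s)$ to be the symbol of
$\gamma(\pi(s))s$ at the identity. Given $\pi(s)$, this symbol is uniform.
For large $j$, with probability greater than $1-\e$ the class of $\pi(s)$
contains both $W\pi(s)$ and a marked pattern. In that case
$\gamma(\pi(gs))g=\gamma(\pi(s))$ for $g\in W$, so $\xi$ is constant on $Ws$.
\hfill$\square$

\begin{proposition}\label{conc}
Let $\zeta$ be a finite-valued measurable function on a Bernoulli shift and
let $\e>0$. The following holds whenever $|W|$ is sufficiently large. Let
$N_1,\ldots,N_r$ be sets of $W$-names of $\zeta$ such that names from
different sets differ in at least $|W|/10$ places. Then, after a most
probable set is removed, the others have total probability less than $\e$.
\end{proposition}
{\it Proof.} Otherwise the sets can be grouped into two unions $N,N'$, each
of probability at least $\e/2$. Let $f$ be the normalized Hamming distance
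from the name of $\zeta$ to $N$. It vanishes on $N$ and is at least $1/10$ on
$N'$, so its standard deviation is at least $\e/20$.

Choose $\zeta^0$, depending on finitely many coordinates, say $k$, such that
$\Pb(\zeta\ne\zeta^0)<(\e/40)^2$. Let $f^0$ be the distance from the name of
$\zeta^0$ to $N$. Then $\|f-f^0\|_2<\e/40$. The function $f^0$ depends on at
most $k|W|$ independent coordinates, and changing one of them changes $f^0$
by at most $k/|W|$. By the Efron--Stein inequality its variance is at most
$k^3/|W|$. For large $|W|$ this is a contradiction. \hfill$\square$
\medskip

We now construct $X_\alpha$ in three steps.
\medskip

(a) {\it The base.} Let $\F_n$, $n\ge0$, be the field with $q_n=2^{n+10}$
elements, and put $\e_n=1/q_n$. For $n\ge1$ let
$$
\Xi_n=(\F_n\setminus\{0\})\times\F_{n-1}\times\{1,2,3,4\}\times\{0,1\}.
$$
Let $B_n$ be a Bernoulli shift on $\Xi_n\cup\{*\}$ as in Proposition
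\ref{rokhlin}. We take the parameters $p$ so small that the entropies of
these shifts have sum less than $h$. Choose a Bernoulli shift $B_0$ such that
the Bernoulli shift $B=\prod_{n\ge0}B_n$ has entropy $h$. Put
$B_{<n}=\prod_{m<n}B_m$ and $B_{\ge n}=\prod_{m\ge n}B_m$. On each $B_m$ fix
an increasing sequence of finite partitions generating its $\sigma$-algebra.

We define $\zeta_n$, $W_n$ and $\xi_n:B_n\to\Xi_n$ inductively, with
$W_0=\{e\}$. The finite-valued function $\zeta_n$ on $B_{<n}$ records
$\xi_1,\ldots,\xi_{n-1}$ and the atoms of the $n$-th partitions of
$B_0,\ldots,B_{n-1}$. We discard its values of probability zero. By
amenability and the mean ergodic theorem there is a finite set
$W_n\supset W_{n-1}$ such that:
\begin{enumerate}
\item[(W1)] $|W_n|\ge4^n$, $|W_{n-1}^{-1}W_n|\le2|W_n|$, and
$|gW_n\triangle W_n|<\e_n|W_n|$ for all $g\in W_{n-1}$ and for the first $n$
elements $g$ of $G$;
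\item[(W2)] the function
$\max_i\big|\Av_{W_n}1_{\{\zeta_n=i\}}/\Pb(\zeta_n=i)-1\big|$ has integral
less than $\e_n$;
\item[(W3)] the conclusion of Proposition \ref{conc} holds for
$\zeta_n,\e_n,W_n$.
\end{enumerate}
Let $\xi_n=(z_n,u_n,v_n,b_n)$ be given by Proposition \ref{rokhlin} for $W_n$
and $\e_n$. By (W1), $(W_n)$ is a tempered F\o lner sequence, so the
pointwise ergodic theorem holds along it for all integrable functions [Li].
Put
$$
C_n=\{s\in B:\ \xi_m\mbox{ is constant on }W_ms\mbox{ for every }m\ge n\}.
$$
Then $\Pb(C_n)\ge1-2\e_n$. Sets and functions on a factor will also be
regarded as sets and functions on its extensions.
\medskip

(b) {\it The polynomials.} Identify $\F_{n+1}$, as a set, with
$\F_n\times\{0,1\}$, writing $y=(y^-,y^+)$. Let
$$
V_n=(\F_n\setminus\{0\})\times\F_{n-1}\times\{0,\ldots,4\}\times\{0,1\}
\times\F_n .
$$
To $t=(z,u,a,b,y)\in V_{n+1}$ assign the polynomial
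$$
P_t(Z)=y^-+uZ+r_1Z^2+r_2Z^3\in\F_n[Z],
$$
where $(r_1,r_2)$ is a fixed injective function of $(z,a,b,y^+)$. Such a
function exists since $40q_n\le q_n^2$. The map $t\mapsto P_t$ is injective.

Let $X$ consist of the pairs $(s,(y_n)_{n\ge1})\in B\times\prod_{n\ge1}\F_n$
such that for all $n$
\begin{equation}\label{chain}
y_n=P_{\tau_{n+1}}(z_n),\qquad\mbox{where }\
\tau_n=(z_n,\,u_n,\,b_{n+1}v_n,\,b_n,\,y_n)\in V_n .
\end{equation}
For fixed $s$, the map $y_{n+1}\mapsto y_n$ is two-to-one and onto, and it
depends only on $\xi_m(s)$, $m\ge n$. Hence $X$ has a unique measure over $B$
for which every $y_n$ is uniform given $s$.

For $g\in G$ and almost every $s$ we have $\xi_m(gs)=\xi_m(s)$ for all large
$m$. Define $g(s,y)$ to be the unique point of $X$ over $gs$ whose second
component agrees with $y$ from some index on. This is a measure preserving
action of $G$.

Note that $\tau_n$ is a function of $\xi_n$ and $\tau_{n+1}$. If
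$\tau_{n+1}=t$ is fixed and $\xi_n$ is uniform, then $\tau_n$ is uniform on a
set $J(t)\subset V_n$. Put $j_n=2(q_n-1)q_{n-1}$ and $\delta_n=3/(q_n-1)$.
Then
\begin{equation}\label{size}
|J(t)|=j_n\ \mbox{ if the bit $b$ of $t$ is }0,\qquad
|J(t)|=4j_n\ \mbox{ if it is }1 .
\end{equation}
Distinct polynomials of degree at most three agree in at most three points.
Therefore
\begin{equation}\label{meet}
|J(t)\cap J(\tilde t)|\le\delta_n|J(t)|\qquad\mbox{for }t\ne\tilde t .
\end{equation}

(c) {\it The cocycle.} Let $\la_1,\la_2,\ldots$ run periodically through the
standard basis of $\Z^d$, and put
$$
c(g,x)=\sum_{n\ge1}\big(b_n(gx)-b_n(x)\big)\la_n .
$$
The sum is almost surely finite and defines a cocycle. Let $\alpha$ be a
measure preserving action of $\Z^d$ on a standard $\sigma$-finite space
$(\Omega,\nu)$. Define $X_\alpha$ to be $X\times\Omega$ with the action
$$
g(x,\omega)=(gx,\alpha_{c(g,x)}\omega).
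$$
Define functions $\omega_n:X_\alpha\to\Omega$ by $\omega_1=\omega$ and
$\omega_n=\alpha_{b_n\la_n}\omega_{n+1}$. Three properties follow directly
from the construction.
\begin{enumerate}
\item[(P1)] If $p\in X_\alpha$ lies over $C_n$, then $(\tau_n,\omega_n)$ is
constant on $W_np$.
\item[(P2)] The coordinates $B_{\ge n}$, $(y_m)_{m\ge n}$, $\omega_n$ define
a factor $X_\alpha^n$, and $X_\alpha=B_{<n}\times X_\alpha^n$ as a measure
preserving $G$-space.
\item[(P3)] The $\sigma$-algebras ${\cal A}_n$ generated by
$(\zeta_n,\tau_n,\omega_n)$ increase to the full $\sigma$-algebra.
\end{enumerate}
For (P2), observe that the conditional distribution of
$((y_m)_{m\ge n},\omega_n)$ given $s$, and the action on these coordinates,
involve only $B_{\ge n}$. The remaining $y_m$ are recovered from
(\ref{chain}).

\begin{proposition}\label{cpe}
If $\alpha$ is ergodic, then $X_\alpha$ is ergodic. If in addition
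$\nu(\Omega)=1$, then $X_\alpha$ is free, is c.p.e., and has entropy $h$.
\end{proposition}
{\it Proof.} (a) Let $I_N$ denote integration over $B_{<N}$ in the
decomposition (P2). We first show that
\begin{equation}\label{tail}
\|I_Nf\|_1\to0\qquad\mbox{for every }f\in L^1(X_\alpha)\mbox{ with }\int f=0 .
\end{equation}
By (P3) we may assume that $f$ is ${\cal A}_n$-measurable. Both $b_n$ and
$b_{n+1}$ can be read from $\tau_n$, so $f$ is a function of
$(\zeta_n,\tau_n,\omega_{n+2})$.

Fix a point of $X_\alpha^{n+2}$ and the values of
$\zeta_n,\xi_n,z_{n+1},v_{n+1},b_{n+1}$. These data determine $y_{n+1}$,
while $u_{n+1}$ remains uniform. By (\ref{chain}), $y_n$ equals $u_{n+1}z_n$
plus a constant, so it is uniform as well. Thus the distribution of
$(\zeta_n,\tau_n)$ does not depend on the point of $X_\alpha^{n+2}$. It
follows that $I_{n+2}f=f_0(\omega_{n+2})$, where $f_0\in L^1(\nu)$ has
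integral zero. Writing $T_m\varphi=\varphi\circ\alpha_{\la_m}$, we obtain
$$
I_Nf=\Big(\prod_{n+2\le m<N}\frac{1+T_m}2\,f_0\Big)(\omega_N).
$$
For any isometry $T$ we have
$\|2^{-k}(1+T)^k(1-T)\|\le2^{1-k}\binom{k}{[k/2]}\to0$. By ergodicity of
$\alpha$ and the Hahn--Banach theorem, the ranges of $1-T_1,\ldots,1-T_d$
span a dense subspace of the functions with integral zero. This proves
(\ref{tail}).
\medskip

(b) Keep the same ${\cal A}_n$-measurable $f$. The norm
$\|f(x,\cdot)\|_{L^1(\nu)}$ takes finitely many values; let $M$ be the
largest. For $N\ge n$ write $f=f_N(\zeta_N,\tau_N,\omega_N)$. Then
$$
I_Nf=\sum_i\Pb(\zeta_N=i)\,f_N(i,\tau_N,\omega_N).
$$
Over $C_N$, property (P1) shows that $\Av_{W_N}f$ is given by the same sum
with $\Av_{W_N}1_{\{\zeta_N=i\}}$ in place of $\Pb(\zeta_N=i)$. Hence (W2)
gives
$$
\|\Av_{W_N}f-I_Nf\|_1\le M\e_N+2M\,\Pb(B\setminus C_N)\to0 .
$$
So $\|\Av_{W_N}f\|_1\to0$. A bounded invariant function therefore annihilates
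all integrable functions with integral zero, and is constant.
\medskip

(c) Suppose now that $\nu(\Omega)=1$. The actions $X_\alpha$ and $X_\alpha^N$
are free, since they have nontrivial Bernoulli factors. Bernoulli shifts are
c.p.e. For free ergodic actions of $G$, the Pinsker algebra of a product is
the product of the Pinsker algebras [GTW]. By (P2), the Pinsker algebra of
$X_\alpha$ is contained in every factor $X_\alpha^N$. By (\ref{tail}) it is
trivial, so $X_\alpha$ is c.p.e.

Finally, let $Q$ be a function on $\Omega$ with $k$ values, fix $n$, and
consider the $W_N$-name of $(y_n,Q(\omega))$ for $N\ge n$. Given $s\in C_N$,
this name is determined by $y_N$ and by the values of $Q$ at no more than
$2^N$ translates of $\omega_N$. Its conditional entropy over $B$ is thus at
most
$$
\log q_N+2^N\log k+2\e_N|W_N|\log(kq_n)=o(|W_N|).
$$
So $X_\alpha$ has zero entropy relative to $B$. By the Abramov--Rokhlin
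formula [WZ], its entropy equals that of $B$, which is $h$. \hfill$\square$
\\

\noindent {\bf 2. Proof of Theorem \ref{machine}}. We first show that
$\tau_n$ can be recovered from a name of $\tau_1$, even if the name contains
errors. For $m\ge1$ let $E_m$ consist of those $s\in C_{m+1}$ for which each
value of $\xi_m$ has frequency at most $2/|\Xi_m|$ on $W_{m+1}s$. By (W2) and
Markov's inequality, $\Pb(B\setminus E_m)\le3\e_{m+1}$. We will use the
following consequence of the definition.
\begin{enumerate}
\item[(P4)] If $x\in E_m$, then $\tau_{m+1}$ has a constant value $t$ on
$W_{m+1}x$. There $\tau_m$ takes values in $J(t)$, each with frequency at
most $2/|J(t)|$.
\end{enumerate}
The function $\varphi=\sum_{m\ge1}1_{B\setminus E_m}$ has integral less than
$1/100$. For $n\ge2$ put
$$
D_n=E_{n-1}\cap\{\Av_{W_n}\varphi<1/100\}.
$$
By the Borel--Cantelli lemma and the pointwise ergodic theorem, almost every
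point belongs to $D_n$ for all large $n$.

\begin{proposition}\label{sep}
If $x,\tilde x\in X$ lie over $D_n$ and $\tau_n(x)\ne\tau_n(\tilde x)$, then
$\tau_1(gx)\ne\tau_1(g\tilde x)$ for at least half of the elements
$g\in W_n$.
\end{proposition}
{\it Proof.} For $1\le m<n$ let
$$
A_m=\{g\in G:\ \tau_m(gx)=\tau_m(g\tilde x),\ \
\tau_{m+1}(gx)\ne\tau_{m+1}(g\tilde x)\}.
$$
The values of $\tau_n$ differ throughout $W_n$. Hence every $g\in W_n$ at
which the values of $\tau_1$ agree belongs to some $A_m$.

Suppose that $gx,g\tilde x\in E_m$, and let $t,\tilde t$ be the values of
$\tau_{m+1}$ at these points. If $t=\tilde t$, then $A_m$ misses $W_{m+1}g$.
Otherwise $\tau_m(kx)\in J(t)\cap J(\tilde t)$ for every
$k\in A_m\cap W_{m+1}g$. In both cases (P4) and (\ref{meet}) give
\begin{equation}\label{local}
|A_m\cap W_{m+1}g|\le2\delta_m|W_{m+1}| .
\end{equation}
For $m=n-1$ we apply this with $g=e$. For $m\le n-2$, (W1) gives
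$$
\sum_{g\in W_n}|A_m\cap W_{m+1}g|=\sum_{w\in W_{m+1}}|A_m\cap wW_n|
\ge|W_{m+1}|\big(|A_m\cap W_n|-\e_n|W_n|\big).
$$
Together with (\ref{local}), this shows that for all $m<n$
$$
\frac{|A_m\cap W_n|}{|W_n|}\le\e_n+2\delta_m
+\Av_{W_n}1_{B\setminus E_m}(x)+\Av_{W_n}1_{B\setminus E_m}(\tilde x).
$$
The sum over $m<n$ is at most $n\e_n+2\sum_m\delta_m+2/100<1/2$.
\hfill$\square$
\\

\noindent {\it Proof of Theorem \ref{machine}}. The map
$\alpha\mapsto X_\alpha$ is continuous, since the cocycle $c$ is fixed. An
isomorphism or a factor map $\theta$ from $\alpha$ to $\beta$ gives the
isomorphism or factor map ${\rm id}\times\theta$. In view of Proposition
\ref{cpe}, it remains to recover $\alpha$ from $X_\alpha$.

Let $\Phi:X_\alpha\to X_\beta$ be an isomorphism, where $\beta$ acts on
$(\Omega',\nu')$. Write $\tau_n'$, $b_n'$, $\omega'$ for the corresponding
functions on $X_\beta$ composed with $\Phi$.
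\medskip

(a) {\it There are measurable functions $F_n$ such that, almost everywhere,
$\tau_n'=F_n(\tau_n,\omega_n)$ for all large $n$.}

By (P3), for some $k\ge2$ there is an ${\cal A}_k$-measurable function $\psi$
with $\Pb(\psi\ne\tau_1')<1/5$. For $n\ge k$ let
$$
H_n=C_n\cap\Phi^{-1}D_n\cap\{\Av_{W_n}1_{\{\psi\ne\tau_1'\}}<1/5\}.
$$
Almost every point lies in $H_n$ for all large $n$.

Take two points of $H_n$ with the same $(\tau_n,\omega_n)$ and different
$\tau_n'$. By Proposition \ref{sep}, the $W_n$-names of $\psi$ at these
points differ in a proportion at least $1/2-2/5=1/10$ of the places. Now
$\psi$ is a function of $(\zeta_n,\tau_n,\omega_n)$. By (P1), the $W_n$-names
of $\zeta_n$ therefore also differ in at least $|W_n|/10$ places.

Thus, when $(\tau_n,\omega_n)$ is fixed, the different values of $\tau_n'$ on
$H_n$ correspond to sets of names of $\zeta_n$ separated as in Proposition
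\ref{conc}. By (P2), the name of $\zeta_n$ is independent of
$(\tau_n,\omega_n)$. Let $F_n(\tau_n,\omega_n)$ be the first $t\in V_n$
maximizing $\Pb(H_n\cap\{\tau_n'=t\}\mid\tau_n,\omega_n)$. By (W3),
$$
\Pb\big(H_n\cap\{\tau_n'\ne F_n(\tau_n,\omega_n)\}\big)\le\e_n ,
$$
and the Borel--Cantelli lemma proves the claim.
\medskip

(b) {\it Almost everywhere, $b_n'=b_n$ for all large $n$.}

Choose $l$ so that the set $L$ on which $\tau_n'=F_n(\tau_n,\omega_n)$ for
all $n\ge l$ has measure greater than $1/2$. For almost every $p$ and all
large $n$, both $p$ and $\Phi p$ lie in $E_n$, and $gp\in L$ for more than
half of the $g\in W_{n+1}$.

Suppose that $b_{n+1}(p)=0$ and $b_{n+1}'(p)=1$ for such an $n$. On
$W_{n+1}p$ the function $\omega_{n+1}$ is constant, so $\omega_n$ is
determined there by $\tau_n$. By (\ref{size}), $(\tau_n,\omega_n)$ takes at
most $j_n$ values on this set. Hence at most $j_n$ values of $\tau_n'$ fill
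more than half of $W_{n+1}p$. But by (P4) and (\ref{size}), each value of
$\tau_n'$ has frequency at most $2/(4j_n)$, a contradiction. The opposite
case is excluded by using $\Phi^{-1}$.
\medskip

(c) By (b) we may define $\kappa=\sum_n(b_n'-b_n)\la_n$ and
$\theta=\beta_{-\kappa}\omega'$. Let $p=(x,\omega)$ and
$\Phi p=(x',\omega')$. Then $\kappa(gp)=\kappa(p)+c(g,x')-c(g,x)$, whence
$\theta(gp)=\beta_{c(g,x)}\theta(p)$. For $\theta_x=\theta(x,\cdot)$ this
says that
$$
\theta_{gx}\circ\alpha_{c(g,x)}=\beta_{c(g,x)}\circ\theta_x .
$$
Consider the function
$(x,\la)\mapsto\beta_{-\la}\circ\theta_x\circ\alpha_\la$ on $X\times\Z^d$,
with values in the Polish space of measurable maps $\Omega\to\Omega'$ modulo
null sets. It is invariant under the action $g(x,\la)=(gx,\la+c(g,x))$. This
action is ergodic, by Proposition \ref{cpe} applied to the translation action
of $\Z^d$ on itself. So the function is constant. In other words, $\theta$
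depends only on $\omega$, and it intertwines $\alpha$ and $\beta$.

We have $\omega'=\beta_\kappa\theta(\omega)$. Since the $\beta$-saturation of
a null set is null, it follows that $\theta_*\nu\ll\nu'$. Both measures are
invariant and $\beta$ is ergodic, so they are equal. In the same way
$\Phi^{-1}$ gives a factor map $\theta':\Omega'\to\Omega$ with
$\omega=\alpha_{-\kappa}\theta'(\omega')$. The two identities imply
$\theta'\theta={\rm id}$ and $\theta\theta'={\rm id}$. Thus $\alpha$ and
$\beta$ are isomorphic. \hfill$\square$
\\

\noindent {\bf 3. Orbits and measure classes}. For a countable alphabet
$\Sigma$, the permutations of $\N$ act on $\Sigma^\N$ by permuting
coordinates. For Borel probability measures on $\Sigma^\N$, write
$\mu\approx\mu'$ if $\sigma\mu$ and $\mu'$ have the same null sets for some
permutation $\sigma$.

\begin{proposition}\label{classes}
For a countably infinite alphabet $\Sigma$, the relation $\approx$ is
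complete.
\end{proposition}
{\it Proof.} Every Borel action of a Polish group is Borel isomorphic to a
continuous action on a Polish space [BK]. So let a Polish group $H$ act
continuously on a Polish space $Z$. Fix a compatible right invariant metric
$d_H<1/4$ on $H$, a countable dense set $\Gamma\subset H$, and a base
$O_0=Z,O_1,O_2,\ldots$ of $Z$. Let $\widehat H$ be the metric completion of
$H$. Given $z\in Z$, put $U_j=\{k\in H:kz\in O_j\}$.
\medskip

(a) {\it Blocks.} A {\it type} is a pair of integers $(j,k)$ with $j\ge0$,
$k\ge1$. A coordinate $w$ of type $(j,k)$ has weight $|w|=4^{-k}$. If $I$ is
a set of coordinates with types, define
$$
\rho(x,y)=\sum_{w:\,x(w)\ne y(w)}|w|,\qquad x,y\in\{0,1\}^I .
$$
Two points form a {\it $j$-edge} if they differ in exactly one coordinate,
and its type is $(j,k)$ for some $k$.

A {\it block} $(I,A,p)$ consists of a finite set $I$ of coordinates with
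types, a nonempty set $A\subset\{0,1\}^I$, and a map $p:A\to H$ such that
\begin{enumerate}
\item[(i)] $d_H(p(x),p(y))<\rho(x,y)$ for $x\ne y$;
\item[(ii)] $p$ sends both ends of every $j$-edge in $A$ into $U_j$.
\end{enumerate}
These are open conditions on $p$. An {\it embedding} of $(I,A,p)$ into
$(I_1,A_1,p_1)$ is a type preserving injection $I\to I_1$, regarded as an
inclusion, together with a word $s\in\{0,1\}^{I_1\setminus I}$. We require
that $x\mapsto(x,s)$ send $A$ into $A_1$ and preserve the values in $H$, and
that restriction to $I$ send $A_1$ into $A$. Embeddings can be composed. We
use two operations.

{\it Amalgamation.} Suppose that $(I,A,p)$ embeds into $(I_i,A_i,p_i)$ with
word $s_i$, $i=1,2$, and that $I_1\cap I_2=I$. In $\{0,1\}^{I_1\cup I_2}$
take the union of $A_1\times\{s_2\}$ and $A_2\times\{s_1\}$. These sets meet
exactly in the copy of $A$, so $p_1$ and $p_2$ combine to one map. Let $x$
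belong only to the first set and $y$ only to the second. The point
$a=(x|_I,s_1,s_2)$ belongs to both, and $\rho(x,y)=\rho(x,a)+\rho(a,y)$. This
gives (i) for $x,y$. They do not form an edge, since they differ both on
$I_1\setminus I$ and on $I_2\setminus I$. So the union is a block, and both
given blocks embed into it over $(I,A,p)$.

{\it Doubling.} Let $(I,A,p)$ and $(I,A,\tilde p)$ be blocks with
$d_H(p,\tilde p)<4^{-k}$ everywhere. Add one coordinate of type $(0,k)$, and
use $p$ on $A\times\{0\}$ and $\tilde p$ on $A\times\{1\}$. By the triangle
inequality the result is a block. Both given blocks embed into it.
\medskip

(b) {\it Generic chains.} A $\Gamma$-block is a block with values in
$\Gamma$. Consider a chain of embeddings of $\Gamma$-blocks $(N_n,M_n,p)$,
$n\ge1$. Call it {\it generic} if it has the following property: whenever a
$\Gamma$-block embeds both into a term of the chain and into another
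$\Gamma$-block, the latter embeds into a later term so that the diagram
commutes.

There are countably many such requirements at each term, so repeated
amalgamation produces a generic chain. For fixed finite data, being a block
is an open condition on $z$. We treat the requirements in a fixed order and
skip those that involve data which are not blocks. The chain then depends on
$z$ in a Borel way.

Full cubes with coordinates of type $(0,1)$ and constant $p$ are blocks.
Hence $\bigcup N_n$ is infinite, and we identify it with $\N$. Using the
words of the embeddings, regard $M=\bigcup M_n$ as a subset of $\{0,1\}^\N$.
Let $\overline M$ be its closure in the product topology. Fix $x_0\in M_1$
and put
$$
\widehat M=\{x\in\overline M:\rho(x,x_0)<\infty\}.
$$
The metric space $(\widehat M,\rho)$ is complete. For $x\in\widehat M$ there
is a unique $x^{(n)}\in M_n$ agreeing with $x$ on $N_n$. It agrees with $x_0$
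elsewhere, so $\rho(x^{(n)},x)\to0$. Thus $M$ is dense in $\widehat M$, and
$p$ extends continuously to $p:\widehat M\to\widehat H$.

Denote by primes the objects associated with a second point $z'$. We claim
that $z$ and $z'$ lie in one orbit if and only if
\begin{equation}\label{iso}
\sigma\overline M=\overline{M'}\ \mbox{ and }\ \rho(\sigma x_0,x_0')<\infty
\ \mbox{ for some type preserving permutation }\sigma .
\end{equation}

(c) Suppose that $z'=kz$. Then $U_j'=U_jk^{-1}$. After multiplying $p'$ on
the right by $k$, we may regard the second chain as a generic chain of
$\Gamma k$-blocks for the same sets $U_j$.

We construct inductively finite sets $A_n\subset\{0,1\}^{I_n}$, points
$a_n\in A_n$, and maps $p_n:A_n\to\Gamma$, $p_n':A_n\to\Gamma k$ with
$d_H(p_n,p_n')<4^{-n}$. Both maps define blocks, and these blocks come with
embeddings into the first and second chain respectively. Write
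$\iota_n,\iota_n':I_n\to\N$ for the maps of coordinates, and $x_n\in M$,
$x_n'\in M'$ for the images of $a_n$. Start with $I_1=\emptyset$, $x_1=x_0$,
$x_1'=x_0'$.

Let $n$ be odd. Take for $(I_{n+1},A_{n+1},p_{n+1})$ a term of the first
chain, of index at least $n$, which receives the embedding of
$(I_n,A_n,p_n)$. Let $a_{n+1}$ be the image of $a_n$. Choose
$p_{n+1}':A_{n+1}\to\Gamma k$ so close to $p_{n+1}$ that it defines a block,
that $d_H(p_{n+1},p_{n+1}')<4^{-n-1}$, and that $d_H(p_n',p_{n+1}')<4^{-n}$
on $A_n$.

Apply doubling to $p_n'$ and $p_{n+1}'|_{A_n}$. By genericity, the embedding
of $(I_n,A_n,p_n')$ into the second chain extends to the double. Restricting
to the other half gives an embedding of $(I_n,A_n,p_{n+1}'|_{A_n})$. It has
the same coordinate map $\iota_n'$, and the image of each point has moved by
$4^{-n}$. By genericity again, it extends to $(I_{n+1},A_{n+1},p_{n+1}')$.
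For even $n$, exchange the roles of the two chains.

In the limit we obtain type preserving bijections
$\iota,\iota':\bigcup I_n\to\N$. Put $\sigma=\iota'\iota^{-1}$. The
projections of $\overline M$ to $\iota(I_n)$ and of $\overline{M'}$ to
$\iota'(I_n)$ both equal $A_n$, so $\sigma\overline M=\overline{M'}$. The
sequences $x_n$ and $x_n'$ are $\rho$-Cauchy. Their limits $x\in\widehat M$
and $x'\in\widehat{M'}$ both read $a_n$ on $I_n$, so $\sigma x=x'$. This
proves (\ref{iso}).
\medskip

(d) Conversely, assume (\ref{iso}). Then $\sigma$ is an isometry of
$\widehat M$ onto $\widehat{M'}$. The group $H$ is a $G_\delta$ subset of
$\widehat H$, so $p^{-1}(H)$ and $(p')^{-1}(H)$ are dense $G_\delta$ sets. By
the Baire theorem there is $x\in\widehat M$ with $p(x)\in H$ and
$p'(\sigma x)\in H$.

Let $p(x)z\in O_j$. If $y\in M$ is close to $x$, then $p(y)\in U_j$. A single
$j$-edge with constant value $p(y)$ is then a $\Gamma$-block. By genericity,
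$y$ is an end of a $j$-edge in $M$. So $\sigma y$ is an end of a $j$-edge in
$\widehat{M'}$. For large $n$, the approximations in $M_n'$ of the two ends
again form a $j$-edge. Hence $p'(\sigma y)$ is in the closure of $U_j'$.
Letting $y\to x$, we conclude that $p'(\sigma x)z'\in\overline{O_j}$. This
holds for every basic neighborhood of $p(x)z$, so $p'(\sigma x)z'=p(x)z$. The
claim is proved.
\medskip

(e) Let $\Sigma$ consist of $0,1,*$ and all types. We define $\mu_z$ as the
average of an atomic and a nonatomic probability measure. The atoms are
words equal to $*$ outside a finite set, of two kinds: the restrictions of
points of $M$ to finite sets, and, for each $w\in\N$, the word carrying only
the type of $w$ at the place $w$. We give them positive masses along a Borel
enumeration. The set of atoms records exactly $\overline M$ and the types.

The nonatomic part is the product measure on $\{0,1\}^\N$ in which the
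coordinate $w$ equals $x_0(w)$ with probability $(1+\sqrt{|w|})/2$. Consider
two such measures with the same weights and base points $x,\tilde x$. By
Kakutani's theorem [Ka], they are equivalent if and only if
$$
\sum_{w:\,x(w)\ne\tilde x(w)}\big(1-\sqrt{1-|w|}\big)<\infty ,
$$
that is, if and only if $\rho(x,\tilde x)<\infty$. Therefore
$\mu_z\approx\mu_{z'}$ is equivalent to (\ref{iso}), and $z\mapsto\mu_z$ is
the required Borel reduction. \hfill$\square$
\\

\noindent {\bf 4. Proof of Theorem \ref{main}}. By Theorem \ref{machine} and
Proposition \ref{classes}, it suffices to reduce $\approx$ to isomorphism of
ergodic $\Z^3$-actions.

The circle $\T$ contains a Cantor set $C$ that is linearly independent over
$\Z$. Fix a Borel injection $r:[0,1]^2\times\Sigma\to C$. Given a probability
measure $\mu$ on $\Sigma^\N$, let $\Pi_\mu$ be the Poisson process on
$$
\Z\times(0,\infty)\times[0,1]\times\Sigma^\N\times\T^\N
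$$
whose intensity is the product of counting measure, two Lebesgue measures,
$\mu$ and Haar measure. Denote its points by $(k,t,\vartheta,x,u)$.
Independently choose {\it labels} $\ell_w$, $w\in\N$, which are independent
and uniform in $[0,1]$.

Two commuting automorphisms act on $[0,1]^\N\times\Pi_\mu$. The first, $S$,
adds $1$ to the coordinate $k$ of every point. The second, $R$, adds
$r(\vartheta,\ell_w,x_w)$ to $u_w$ for every point and every $w$. Put
$$
\Omega_\mu=\big([0,1]^\N\times\Pi_\mu\big)^\Z .
$$
Let $\alpha_\mu$ be the $\Z^3$-action generated by the diagonal actions of
$R$ and $S$ and by the shift of the factors. It is ergodic because this shift
is Bernoulli.

For each $k$, list the Poisson points in increasing order of $t$. Then
$\alpha_\mu$ is a fixed Borel action on a fixed standard Borel space, with a
nonatomic invariant measure depending on $\mu$ in a Borel way. Identify this
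space with $[0,1]$ and pass to Lebesgue measure by the distribution function.
This makes $\mu\mapsto\alpha_\mu$ a Borel map into the space of actions.
\medskip

(a) Suppose that $\mu\approx\mu'$. A permutation $\sigma$, applied
simultaneously to $\ell$, $x$ and $u$, gives an isomorphism of $\alpha_\mu$
and $\alpha_{\sigma\mu}$. So we may assume that $\mu'=f\mu$ with
$0<f<\infty$. The change of coordinate $t\mapsto t/f(x)$ carries the
intensity of $\Pi_\mu$ to that of $\Pi_{\mu'}$. Applied to every point in
every factor, it is an isomorphism of $\alpha_\mu$ and $\alpha_{\mu'}$.
\medskip

(b) Conversely, let $\Psi:\Omega_\mu\to\Omega_{\mu'}$ be an isomorphism.
Denote the labels in the $j$-th factor by $\ell^j_w$. For
$\omega\in\Omega_\mu$, let $\Delta(\omega)$ be the set of all triples
$(\vartheta,\ell^j_w,x_w)$, where $j\in\Z$, $w\in\N$, and
$(k,t,\vartheta,x,u)$ is a point of the $j$-th factor.

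Almost surely all labels are distinct, and so are the coordinates $\vartheta$
of all points. The rotation numbers in the definition of $R$ are then
distinct elements of $C$. So the ergodic component of $R$ through $\omega$ is
a rotation of an infinite torus, and its group of eigenvalues is generated by
$r(\Delta(\omega))$. This group meets $C$ exactly in $r(\Delta(\omega))$.
Since $\Psi$ maps ergodic components isomorphically to ergodic components,
\begin{equation}\label{delta}
\Delta(\Psi\omega)=\Delta(\omega)\quad\mbox{almost everywhere.}
\end{equation}

The automorphism $S$ fixes the array $\ell=(\ell^j_w)$ and acts as a
Bernoulli shift on the remaining data. So its invariant $\sigma$-algebra is
generated by $\ell$. Hence the array $\ell'$ of $\Psi\omega$ is a function of
$\ell$, and $\Psi$ carries the conditional measure given $\ell$ to the
conditional measure given $\ell'$. Fix a typical $\ell$.

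Each nonempty $\vartheta$-section of $\Delta(\omega)$ is the set
$\{(\ell^j_w,x_w):w\in\N\}$ of a single Poisson point. By (\ref{delta}), the
labels of the $0$-th factor of $\omega$ form the set of labels of some factor
of $\Psi\omega$, say the $j$-th. Thus $\ell^0_w=(\ell')^j_{\sigma(w)}$ for a
permutation $\sigma$. Both $j$ and $\sigma$ are determined by $\ell$.

Using (\ref{delta}) once more, we see that $\sigma$ carries the set of words
$x$ occurring in the $0$-th factor of $\omega$ onto the set of words
occurring in the $j$-th factor of $\Psi\omega$. Given the labels, these sets
are infinite independent samples from $\mu$ and from $\mu'$ respectively. A
Borel set is null exactly when such a sample almost surely misses it.
Therefore $\sigma\mu$ and $\mu'$ have the same null sets. \hfill$\square$
\\

\noindent {\bf 5. Corollaries}. In this section $G$ is any countably infinite
amenable group and $0<h\le\infty$. The first statement removes the assumption
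of an element of infinite order from the existence theorem of [DGRS]. It
applies, for instance, to the Grigorchuk group.

\begin{corollary}
$G$ has continuum many pairwise nonisomorphic free c.p.e.\ actions of entropy
$h$ which are not Bernoulli.
\end{corollary}
{\it Proof.} Apply Theorem \ref{machine} to the irrational rotations. By
[OW2], Bernoulli shifts of equal entropy are isomorphic, so at most one of
the resulting classes is Bernoulli. \hfill$\square$

\begin{corollary}
Isomorphism of free c.p.e.\ actions of $G$ with entropy $h$ is neither Borel
nor classifiable by countable structures. Conjugacy of homeomorphisms of a
Cantor set, homeomorphism of compact metric spaces, and isomorphism of
probability preserving actions of any countable group are all Borel reducible
to it.
\end{corollary}
{\it Proof.} There are orbit relations that are not Borel, and orbit
relations that are not classifiable by countable structures [Hj1]. Of the
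three relations listed, the first and third are orbit relations, and the
second is Borel reducible to one [Z]. Now apply Theorem \ref{main}.
\hfill$\square$

\begin{corollary}
Let $C$ be a Cantor set. Isomorphism of shift invariant c.p.e.\ probability
measures with entropy $h$ on the Cantor set $C^G$ is complete.
\end{corollary}
{\it Proof.} Fix a Borel injection $i$ of the probability space into $C$. To
an action assign the distribution of $x\mapsto(i(g^{-1}x))_{g\in G}$. This
assignment is Borel and does not change the isomorphism class.
\hfill$\square$
\medskip

For $G=\Z$, examples of the following kind were constructed by Hoffman [Ho].

\begin{corollary}
$G$ has two nonisomorphic free c.p.e.\ actions of entropy $h$, each of which
is a factor of the other.
\end{corollary}
{\it Proof.} There are two nonisomorphic ergodic automorphisms, each a factor
of the other [Ru]. Apply Theorem \ref{machine} with $d=1$. \hfill$\square$

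\begin{thebibliography}{DGRS}

\bibitem[BK]{BK} H.~Becker, A.S.~Kechris, {\it The descriptive set theory of
Polish group actions}, Cambridge University Press, 1996.

\bibitem[BDM]{BDM} S.~Bezuglyi, A.H.~Dooley, K.~Medynets, The Rokhlin lemma
for homeomorphisms of a Cantor set, {\it Proc. Amer. Math. Soc.} 133 (2005).

\bibitem[B]{B} J.~Buzzi et al., Open questions in descriptive set theory and
dynamical systems, arXiv:2305.00248.

\bibitem[CL]{CL} G.~Ceillier, C.~Leuridan, Filtrations at the threshold of
standardness, {\it Probab. Theory Related Fields} 158 (2014).

\bibitem[D1]{D1} X.~Dai, W.~Deng, Y.~Shi, T.~Wu, Y.~Yang, The Borel
complexity of conjugacy for Cantor minimal systems, arXiv:2609.12031.

\bibitem[D2]{D2} X.~Dai, W.~Deng, Y.~Shi, T.~Wu, Y.~Yang, The Borel
complexity of conjugacy for minimal compact systems, arXiv:2612.11836.

\bibitem[DGRS]{DGRS} A.H.~Dooley, V.Ya.~Golodets, D.J.~Rudolph,
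S.D.~Sinel'shchikov, Non-Bernoulli systems with completely positive entropy,
{\it Ergodic Theory Dynam. Systems} 28 (2008).

\bibitem[FRW]{FRW} M.~Foreman, D.J.~Rudolph, B.~Weiss, The conjugacy problem
in ergodic theory, {\it Ann. of Math.} 173 (2011).

\bibitem[FW1]{FW1} M.~Foreman, B.~Weiss, An anti-classification theorem for
ergodic measure preserving transformations, {\it J. Eur. Math. Soc.} 6
(2004).

\bibitem[FW2]{FW2} M.~Foreman, B.~Weiss, The isomorphism problem for group
actions, arXiv:2507.06257.

\bibitem[GK]{GK} M.~Gerber, P.~Kunde, Non-classifiability of Kolmogorov
diffeomorphisms up to isomorphism, arXiv:2307.13823.

\bibitem[GTW]{GTW} E.~Glasner, J.-P.~Thouvenot, B.~Weiss, Entropy theory
without a past, {\it Ergodic Theory Dynam. Systems} 20 (2000).

\bibitem[Hj1]{Hj1} G.~Hjorth, {\it Classification and orbit equivalence
relations}, Amer. Math. Soc., 2000.

\bibitem[Hj2]{Hj2} G.~Hjorth, On invariants for measure preserving
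transformations, {\it Fund. Math.} 169 (2001).

\bibitem[Ho]{Ho} C.~Hoffman, A $K$ counterexample machine, {\it Trans. Amer.
Math. Soc.} 351 (1999).

\bibitem[Ka]{Ka} S.~Kakutani, On equivalence of infinite product measures,
{\it Ann. of Math.} 49 (1948).

\bibitem[LL]{LL} M.~Lema\'nczyk, E.~Lesigne, Ergodicity of Rokhlin cocycles,
{\it J. Anal. Math.} 85 (2001).

\bibitem[Li]{Li} E.~Lindenstrauss, Pointwise theorems for amenable groups,
{\it Invent. Math.} 146 (2001).

\bibitem[MS]{MS} K.~Marton, P.C.~Shields, The positive-divergence and
blowing-up properties, {\it Israel J. Math.} 86 (1994).

\bibitem[O]{O} D.S.~Ornstein, Bernoulli shifts with the same entropy are
isomorphic, {\it Adv. Math.} 4 (1970).

\bibitem[OS]{OS} D.S.~Ornstein, P.C.~Shields, An uncountable family of
$K$-automorphisms, {\it Adv. Math.} 10 (1973).

\bibitem[OW1]{OW1} D.S.~Ornstein, B.~Weiss, Ergodic theory of amenable group
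actions. I: The Rohlin lemma, {\it Bull. Amer. Math. Soc.} 2 (1980).

\bibitem[OW2]{OW2} D.S.~Ornstein, B.~Weiss, Entropy and isomorphism theorems
for actions of amenable groups, {\it J. Anal. Math.} 48 (1987).

\bibitem[Ru]{Ru} D.J.~Rudolph, An example of a measure preserving map with
minimal self-joinings, and applications, {\it J. Anal. Math.} 35 (1979).

\bibitem[Ts]{Ts} B.~Tsirelson, Brownian local minima, random dense countable
sets and random equivalence classes, {\it Electron. J. Probab.} 11 (2006).

\bibitem[WZ]{WZ} T.~Ward, Q.~Zhang, The Abramov--Rokhlin entropy addition
formula for amenable group actions, {\it Monatsh. Math.} 114 (1992).

\bibitem[Z]{Z} J.~Zielinski, The complexity of the homeomorphism relation
between compact metric spaces, {\it Adv. Math.} 291 (2016).

\end{thebibliography}

\end{document}
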